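\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\1{{\bf 1}}
\def\sA{{\mathcal A}}
\def\sE{{\mathcal E}}
\def\sN{{\mathcal N}}
\def\sW{{\mathcal W}}
\def\eps{\varepsilon}
\def\rad{\operatorname{rad}}
\def\pf{\noindent{\bf Proof.} }
\def\qed{{\hfill $\Box$ \bigskip}}

\title{\Large\bf Accessibility and the infinite self-avoiding walk with long-range steps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the strictly self-avoiding walk on $\Z^d$ with step weights comparable to $|x|^{-d-\alpha}$. For $\alpha<\max\{1,d/2\}$ we prove that the $n$-step walk converges in law to an infinite self-avoiding walk. No small parameter is needed, and the result covers $d=1$, $1/2\le\alpha<1$, where the model is at or below its upper critical dimension. For $\alpha<1$ we also show that the critical two-point function is comparable to $|x|^{\alpha-d}$ and that the critical walk to a distant point has the same limit. As an application, the partition function grows purely exponentially whenever $\alpha<d/2$.
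\end{abstract}

\section{Introduction and setup}

The uniform measures on self-avoiding walks of different lengths are not consistent, so they do not define a stochastic process. The natural substitute is the \emph{infinite self-avoiding walk}, the limit in law of the $n$-step walk as $n\to\infty$. It is an old problem to show that this limit exists, see Section 6.7 of \cite{MS}. For the nearest-neighbor walk on $\Z^d$, the problem was solved by the lace expansion in \cite{L} for large $d$ and in \cite{HS} for $d\ge5$. For walks confined to a half-space it was solved in \cite{LSW}, by means of the renewal structure of bridges found in \cite{K}. We know of no solution in the whole of $\Z^d$ for $d=2,3,4$.

The same problem arises for the long-range walk, in which a step $x$ has weight of order $|x|^{-d-\alpha}$. The upper critical dimension is then $2\min\{\alpha,2\}$. This model has been studied in two perturbative settings.

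In the first setting, $d>2\min\{\alpha,2\}$ and the step distribution is sufficiently spread out. There the lace expansion gives the bubble condition \cite{HHS}, purely exponential growth and the scaling limit \cite{He,CS11}, and the asymptotics of the critical two-point function \cite{CS15}.

In the second setting, $d\le3$, $\alpha$ is slightly larger than $d/2$, and self-avoidance is replaced by a sufficiently weak repulsion. Critical exponents were computed there by the renormalization group in \cite{S}. The decay $|x|^{\alpha-d}$ of the critical two-point function, predicted in \cite{FMN,Sak}, was proved in \cite{LoSW}. These two papers do not construct an infinite walk.

Our goal is to construct the infinite strictly self-avoiding walk for every $\alpha<\max\{1,d/2\}$, with no small parameter. For $d\le4$ this range contains all models above the upper critical dimension. For $d=1$ it also contains the interval $1/2\le\alpha<1$, on which the bubble diagram turns out to be infinite. To our knowledge, no construction was available in this interval, nor for general step weights in the rest of the range. We do not treat $\alpha\ge\max\{1,d/2\}$ or the nearest-neighbor walk.

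The idea comes from the work of Kim, Song and Vondra\v{c}ek \cite{KSV} on jump processes, which builds on \cite{BKK}. They show that an accessible boundary point, finite or infinite, carries a single Martin boundary point. Harmonic functions approximately factorize across a long jump, and accessibility, which is the divergence of an integral of the Green function, ensures that such jumps matter on infinitely many scales. The self-avoiding walk is not a Markov process on $\Z^d$, so their theorems do not apply to it, but both ingredients have counterparts.

We turn to the precise setting. Let $d\ge1$, let $|x|$ be the supremum norm, and put $B_r=\{x\in\Z^d:|x|\le r\}$. The following is assumed throughout.

\medskip\noindent
\textbf{Assumption D:} $D$ is a symmetric probability distribution on $\Z^d$ with $D(0)=0$, and there are $\alpha>0$ and $\kappa\ge1$ such that
$$
\kappa^{-1}|x|^{-d-\alpha}\le D(x)\le\kappa|x|^{-d-\alpha},\qquad x\ne0 .
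$$

A \emph{walk} is a finite sequence $\zeta=(\zeta_0,\dots,\zeta_n)$ of \emph{distinct} points of $\Z^d$. It starts at $0$ unless we say otherwise, and $\sW$ is the set of all walks starting at $0$. We write $|\zeta|=n$, $e(\zeta)=\zeta_n$ and $\rad\zeta=\max_i|\zeta_i|$. For $b\notin\zeta$, the walk $\zeta b$ is obtained by appending the point $b$. The notation $\zeta\preceq\gamma$ means that $\zeta$ is an initial segment of $\gamma$. Put
$$
w(\zeta)=\prod_{i=1}^{|\zeta|}D(\zeta_i-\zeta_{i-1}),\qquad c_n=\sum_{|\zeta|=n}w(\zeta).
$$
The law $\P_n$ of the $n$-step self-avoiding walk gives mass $w(\zeta)/c_n$ to each walk of length $n$.

Since $c_{n+m}\le c_nc_m$ and $\kappa^{-n}\le c_n\le1$, the limit $\mu=\lim c_n^{1/n}\in(0,1]$ exists and $c_n\ge\mu^n$. Let $z_c=1/\mu$ and
$$
W_z(\zeta)=z^{|\zeta|}w(\zeta),\qquad W=W_{z_c}.
$$
We regard $W_z$ as a measure on walks. The susceptibility $\chi(z)=W_z(\sW)$ is finite for $z<z_c$. The critical two-point function is
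$$
G(x)=W(\{\zeta\in\sW:e(\zeta)=x\}).
$$
Its finiteness is not clear a priori.

For a probability measure $Q$ on finite or infinite self-avoiding walks from $0$, write $Q[\zeta]=Q(\{\gamma:\zeta\preceq\gamma\})$. A probability measure $\nu$ on infinite self-avoiding walks from $0$ will be called \emph{dominated} if
$$
\nu[\zeta]\le W(\zeta)\qquad\text{for all }\zeta\in\sW .
$$
Here is the main result.

\begin{thm}\label{t:main}
Suppose that $\alpha<\max\{1,d/2\}$.

\noindent(a) There is exactly one dominated measure $\nu$.

\noindent(b) The infinite self-avoiding walk exists and has law $\nu$, that is,
$$
\lim_{n\to\infty}\P_n[\zeta]=\nu[\zeta]\qquad\text{for all }\zeta\in\sW .
$$
\end{thm}

Instead of the length, one may send the endpoint to infinity. The next theorem is the analog of the uniqueness of the Martin boundary point at infinity.

\begin{thm}\label{t:martin}
Suppose that $\alpha<1$.

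\noindent(a) $G(x)\asymp(1+|x|)^{\alpha-d}$ on $\Z^d$.

\noindent(b) For every $y\in\Z^d$, $\lim_{|x|\to\infty}G(x-y)/G(x)=1$.

\noindent(c) Let $\P^x$ give mass $W(\gamma)/G(x)$ to each walk $\gamma$ from $0$ to $x$. Then $\lim_{|x|\to\infty}\P^x[\zeta]=\nu[\zeta]$ for all $\zeta\in\sW$.
\end{thm}

By (a), the bubble diagram $\mathsf B:=\sum_xG(x)^2$ is infinite when $d=1$ and $1/2\le\alpha<1$. In the rest of our range we obtain mean-field behavior without a spread-out assumption.

\begin{thm}\label{t:growth}
Suppose that $\alpha<d/2$.

\noindent(a) $\mathsf B<\infty$.

\noindent(b) The probability $p$ that two independent walks with law $\nu$ meet only at $0$ is positive, and $\lim_{n\to\infty}c_n/\mu^n=1/p$.
\end{thm}

Several other ideas are borrowed. Lemma \ref{l:ratio} follows Kesten's proof of his ratio limit theorem \cite{K}, although long steps allow us to dispense with the pattern theorem. Lemma \ref{l:box} is a variant of his bound on the weight of irreducible bridges. Dominated measures are flows on the tree of walks, and we compare them with cutsets as in \cite{Ly}. Averaging an exit distribution over the radius goes back to \cite{B}, and was used for long-range percolation in \cite{BB}. Our two-point function estimates parallel Hutchcroft's non-perturbative results for long-range percolation \cite{H22,H24,H1,H2}, from which we take the use of a cutoff on the step length. The differential inequality in Section 5 is from \cite{BFF}. All the statements that we need are proved below.

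The paper is organized as follows. Section 2 shows that subsequential limits of $\P_n$ are dominated, and reduces uniqueness to finding cutsets of weight close to one. In Section 3, for $\alpha<1$, we estimate $G$, prove the approximate factorization, and build such cutsets by an accessibility argument. In Section 4 we build them for $\alpha<d/2$ and complete the proofs of Theorems \ref{t:main} and \ref{t:martin}. Theorem \ref{t:growth} is proved in the last section.

Notation: The letters $c$ and $C$ denote positive finite constants that depend only on $d$ and $D$ and may vary from line to line. We write $f\asymp g$ if $cg\le f\le Cg$, and $a\wedge b$, $a\vee b$ for the minimum and maximum. Put
$$
\lambda(s):=\sum_{|x|>s}D(x)\asymp s^{-\alpha},\qquad s\ge1 .
$$
When a walk is cut at some of its vertices, the pieces are walks and their weights multiply. We often get upper bounds by doing this and then ignoring the mutual avoidance of the pieces.

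\section{Dominated measures}

In this section $\alpha>0$ is arbitrary.

\subsection{Existence}

\begin{lemma}\label{l:ratio}
$\lim_{n\to\infty}c_{n+1}/c_n=\mu$.
\end{lemma}
\pf Let $|\gamma|=n\ge1$, $1\le i\le n$ and $y\notin\gamma$. Let $\gamma^{i,y}$ be the walk obtained by inserting $y$ between $\gamma_{i-1}$ and $\gamma_i$, and put
$$
q_\gamma(i,y):=\frac{w(\gamma^{i,y})}{w(\gamma)}=\frac{D(y-\gamma_{i-1})D(\gamma_i-y)}{D(\gamma_i-\gamma_{i-1})},\qquad
I(\gamma):=\sum_{i=1}^n\sum_{y\notin\gamma}q_\gamma(i,y).
$$
One of the two new steps is at least half as long as the old one. Hence, with $K=2^{d+\alpha}\kappa^2$,
$$
q_\gamma(i,y)\le K\big(D(y-\gamma_{i-1})+D(y-\gamma_i)\big).
$$
It follows that $\sum_yq_\gamma(i,y)\le2K$ for each $i$. Because the vertices of $\gamma$ are distinct, also $\sum_iq_\gamma(i,y)\le2K$ for each $y$. Every insertion $(i',y')$ with $i'\ne i$ and $y'\ne y$ can still be made in $\gamma^{i,y}$, with the same factor. Therefore
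\begin{equation}\label{e:I}
I(\gamma^{i,y})\ge I(\gamma)-4K .
\end{equation}

Deleting any of the $n$ interior vertices of a walk of length $n+1$ leaves a walk. So for $f\ge0$,
$$
n\sum_{|\gamma'|=n+1}w(\gamma')f(\gamma')=\sum_{|\gamma|=n}w(\gamma)\sum_{i,y}q_\gamma(i,y)f(\gamma^{i,y}).
$$
Write $\phi_n=c_{n+1}/c_n\in(0,1]$ and let $\E_n$ be the expectation under $\P_n$. The choice $f=1$ gives $n\phi_n=\E_nI$. The choice $f=I$, together with \eqref{e:I} and Jensen's inequality, gives
$$
n(n+1)\phi_n\phi_{n+1}\ge\E_n[I(I-4K)]\ge n\phi_n(n\phi_n-4K).
$$
Thus $\phi_{n+1}\ge\phi_n-K'/n$ with $K'=1+4K$, and for $\delta>0$,
\begin{equation}\label{e:slow}
\phi_m\ge\phi_n-K'\delta\qquad\text{whenever }n\le m\le(1+\delta)n .
\end{equation}
Since $\log c_n=n\log\mu+o(n)$, the geometric means of $\phi_m$ over $n\le m\le(1+\delta)n$ and over $n/(1+\delta)\le m\le n$ both tend to $\mu$. By \eqref{e:slow}, the first fact gives $\limsup\phi_n\le\mu+K'\delta$, and the second gives $\liminf\phi_n\ge\mu-K'\delta$. Now let $\delta\to0$. \qed

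By Kolmogorov's extension theorem, a function $m:\sW\to[0,1]$ has the form $m(\zeta)=\nu[\zeta]$, for a probability measure $\nu$ on infinite self-avoiding walks, provided that it equals $1$ at the walk of length zero and
\begin{equation}\label{e:cons}
m(\zeta)=\sum_{b\notin\zeta}m(\zeta b),\qquad\zeta\in\sW .
\end{equation}
The measure $\nu$ is determined by $m$.

\begin{lemma}\label{l:exist}
Every subsequence of $(\P_n)$ has a further subsequence along which $\P_n[\zeta]\to\nu[\zeta]$ for all $\zeta\in\sW$, where $\nu$ is a dominated measure.
\end{lemma}
\pf As $\sW$ is countable, we can arrange that $\P_n[\zeta]\to m(\zeta)$ for all $\zeta$. For $n\ge|\zeta|$ we have $\P_n[\zeta]\le w(\zeta)c_{n-|\zeta|}/c_n$, so $m\le W$ by Lemma \ref{l:ratio}. For $n>|\zeta|$ we have $\P_n[\zeta]=\sum_{b\notin\zeta}\P_n[\zeta b]$. By the same bound, the terms are at most $D(b-e(\zeta))$ times a constant depending on $\zeta$. Dominated convergence gives \eqref{e:cons}. \qed

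\subsection{A criterion for uniqueness}

A set $\Gamma\subset\sW$ is called a \emph{section} if none of its elements is an initial segment of another, and $\sum_{\xi\in\Gamma}\nu[\xi]=1$ for every dominated $\nu$.

\begin{lemma}\label{l:crit}
Suppose that $\Gamma_j$ are sections with $\limsup_jW(\Gamma_j)\le1$, and that $W(\{\xi\in\Gamma_j:|\xi|<k\})\to0$ for every $k$. Then every dominated measure $\nu$ satisfies
$$
\nu[\zeta]=\lim_{j\to\infty}W(\{\xi\in\Gamma_j:\zeta\preceq\xi\}),\qquad\zeta\in\sW .
$$
In particular, there is only one dominated measure.
\end{lemma}
\pf The numbers $W(\xi)-\nu[\xi]$, $\xi\in\Gamma_j$, are non-negative, and their sum $W(\Gamma_j)-1$ tends to $0$. Moreover, $\nu$-almost every infinite walk has exactly one initial segment in $\Gamma_j$, so
$$
0\le\nu[\zeta]-\sum_{\xi\in\Gamma_j,\ \zeta\preceq\xi}\nu[\xi]\le W(\{\xi\in\Gamma_j:|\xi|<|\zeta|\})\to0 .
$$
These two facts give the claim. \qed

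\subsection{Confined walks and walks with bounded steps}

Put $S(r):=W(\{\zeta\in\sW:\zeta\subset B_r\})$.

\begin{lemma}\label{l:box}
$S(r)\le Cr^\alpha$ for all $r\ge1$.
\end{lemma}
\pf We may assume that $r$ is an integer. Let $\Pi$ be the finite set of walks $\zeta b$ with $\zeta\subset B_r$ and $b\in(4r,0,\dots,0)+B_r$. The last step has length at most $6r$, so $W(\Pi)\ge cr^{-\alpha}S(r)$.

Concatenate $k$ elements of $\Pi$, translating each to start where the previous one ends. Each piece increases the first coordinate by at least $3r$. Hence the boxes of radius $r$ centered at $0$ and at the endpoints of the pieces are disjoint, and the result is self-avoiding. It determines the pieces, since each piece ends on first leaving the box centered at its starting point. Thus $W_z(\Pi)^k\le\chi(z)<\infty$ for all $k$ and all $z<z_c$. So $W_z(\Pi)\le1$, and letting $z\uparrow z_c$ gives $W(\Pi)\le1$. \qed

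For an integer $s\ge1$, let $\sA_s$ be the set of walks all of whose steps have length at most $s$, and put
$$
G_s(x)=W(\{\zeta\in\sA_s:e(\zeta)=x\}),\qquad D_s(x)=D(x)\1_{\{s/2<|x|\le s\}} .
$$
Cutting a walk at both ends of its first longest step, we get
\begin{equation}\label{e:longest}
G(x)\le z_c\sum_{s=1,2,4,\dots}(G_s*D_s*G_s)(x),\qquad x\ne0 .
\end{equation}
Note also that $G(0)=1$.

\section{Accessibility and approximate factorization}

Throughout this section $\alpha<1$. We use this through the estimate
\begin{equation}\label{e:mean}
\sum_{|x|\le s}D(x)\,(|x|\wedge r)\le C(r\wedge s)^{1-\alpha},\qquad r\ge1,\quad 1\le s\le\infty .
\end{equation}

\subsection{Exit weights and the two-point function}

For $\sN\subset\sW$, an integer $\rho\ge1$ and $1\le s\le\infty$, define
$$
\sE_s(\sN,\rho):=\{\zeta b:\ \zeta\in\sN,\ \zeta\subset B_\rho,\ b\notin B_\rho,\ |b-e(\zeta)|\le s\},
$$
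and write $\sE=\sE_\infty$. We say that infinity is \emph{accessible through} $\sN$ if
\begin{equation}\label{e:access}
\sum_{\zeta\in\sN}W(\zeta)\,(1\vee\rad\zeta)^{-\alpha}=\infty ,
\end{equation}
and \emph{inaccessible} otherwise. The factor $(1\vee\rad\zeta)^{-\alpha}$ is comparable to the weight of the steps longer than the radius of $\zeta$. So \eqref{e:access} corresponds to the divergence, in \cite{BKK,KSV}, of the integral of the Green function against the jump kernel.

\begin{lemma}\label{l:exit}
(a) For every $\sN$, $s$ and integer $r\ge1$ there is an integer $\rho\in[r,2r)$ such that
$$
W(\sE_s(\sN,\rho))\le C\,\frac{(r\wedge s)^{1-\alpha}}{r}\,W(\{\zeta\in\sN:\zeta\subset B_{2r}\}).
$$
(b) If infinity is inaccessible through $\sN$, then $\liminf_{\rho\to\infty}W(\sE(\sN,\rho))=0$.

\noindent(c) Infinity is accessible through $\sW$, and $S(r)\ge cr^\alpha$ for all $r\ge1$.
\end{lemma}
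\pf (a) A walk $\zeta b$ can belong to $\sE_s(\sN,\rho)$ only if $|e(\zeta)|\le\rho<|b|$. At most $|b-e(\zeta)|\wedge r$ integers $\rho\in[r,2r)$ satisfy this. Average over $\rho$ and use \eqref{e:mean}.

(b) We have $r^{-\alpha}\1_{\{\rad\zeta\le2r\}}\le2^\alpha(1\vee\rad\zeta)^{-\alpha}$. By dominated convergence, $r^{-\alpha}W(\{\zeta\in\sN:\zeta\subset B_{2r}\})\to0$. Now apply (a) with $s=\infty$.

(c) A dominated measure exists by Lemma \ref{l:exist}, and every infinite self-avoiding walk leaves $B_\rho$. Hence $W(\sE(\sW,\rho))\ge1$ for every $\rho$. Accessibility follows from (b). Part (a) gives $S(2r)\ge cr^\alpha$ for integers $r\ge1$, which suffices because $S$ is non-decreasing and $S\ge1$. \qed

\begin{lemma}\label{l:cutoff}
For all integers $s\ge1$ and all $t\ge0$,
$$
\sum_{|x|\ge t}G_s(x)\le Cs^\alpha\exp(-ct/s).
$$
\end{lemma}
\pf Let $T\ge1$ be an integer. By Lemma \ref{l:exit}(a) with $r=Ts$ and Lemma \ref{l:box}, there is $\rho\in[Ts,2Ts)$ with
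$$
W(\sE_s(\sA_s,\rho))\le C\frac{s^{1-\alpha}}{Ts}(Ts)^\alpha=CT^{\alpha-1}.
$$
Fix $T$, independent of $s$, so that this is at most $1/2$. Cut a walk in $\sA_s$ when it first leaves the box of radius $\rho$ around its starting point, and repeat with the remainder. Up to translation, this produces $k\ge0$ elements of $\sE_s(\sA_s,\rho)$ followed by a walk contained in $B_\rho$. The walks with a given $k$ have total weight at most $2^{-k}S(\rho)\le C2^{-k}s^\alpha$, and they end in $B_{3Ts(k+1)}$. Sum over those $k$ for which $3Ts(k+1)\ge t$. \qed

\noindent\textbf{Proof of Theorem \ref{t:martin}(a)}:
By Assumption \textbf{D} and Lemma \ref{l:cutoff},
$$
(G_s*D_s*G_s)(x)\le Cs^{-d-\alpha}\sum_{|u|+|v|\ge|x|-s}G_s(u)G_s(v)\le Cs^{\alpha-d}\exp(-c|x|/s).
$$
Since $\alpha<d$, summing over dyadic $s$ in \eqref{e:longest} gives the upper bound.

For the lower bound let $|x|\ge3$ and $r=|x|/3$. Follow a walk from $0$ inside $B_r$ by one step into the disjoint box $x+B_r$, and then by a walk inside that box ending at $x$. By the symmetry of $D$ and Lemma \ref{l:exit}(c),
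$$
G(x)\ge c|x|^{-d-\alpha}S(r)^2\ge c|x|^{\alpha-d}.
$$
For $0<|x|<3$ use $G(x)\ge z_cD(x)$. \qed

\subsection{Factorization at a leap}

Let $L\ge4$ be an integer. The $i$-th step of a finite or infinite walk $\gamma$ is called a \emph{leap} if
$$
i>L\qquad\text{and}\qquad|\gamma_i|>L\max_{j<i}|\gamma_j| .
$$
Let $\sN_L$ be the set of walks with no leap, and let $\Gamma_L$ be the set of walks whose last step is their first leap. Thus
\begin{equation}\label{e:Gamma}
\Gamma_L=\{\zeta b:\ \zeta\in\sN_L,\ |\zeta|\ge L,\ |b|>L\rad\zeta\}.
\end{equation}
For $\zeta$ and $b$ as in \eqref{e:Gamma} we have $|e(\zeta)|\le|b|/4$, and therefore
\begin{equation}\label{e:rate}
D(b-e(\zeta))\asymp|b|^{-d-\alpha},\qquad\sum_{|b|>L\rad\zeta}D(b-e(\zeta))\asymp(L\rad\zeta)^{-\alpha}.
\end{equation}

We first show that returning after a leap is costly, uniformly in the scale.

\begin{lemma}\label{l:return}
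There is a constant $C_0$ with the following property. If $r\ge1$ and $|b|>Lr$, then the walks from $b$ whose last vertex is their only vertex in $B_r$ have total $W$-weight at most
$$
\eps_L:=C_0L^{\alpha-d}.
$$
\end{lemma}
\pf Put $k(u)=\sum_{y\in B_r}D(y-u)$. Cutting before the last step bounds the weight by $z_c\sum_{u\notin B_r}G(u-b)k(u)$.

For each $x$, at most $Cr^{d-1}(|x|\wedge r)$ points $y\in B_r$ satisfy $y+x\notin B_r$. So $\sum_{u\notin B_r}k(u)\le Cr^{d-\alpha}$ by \eqref{e:mean}. By Theorem \ref{t:martin}(a), the points $u$ with $|u-b|\ge|b|/2$ therefore contribute at most $C(r/|b|)^{d-\alpha}$.

The other points are at distance at least $|b|/4$ from $B_r$, so they satisfy $k(u)\le Cr^d|b|^{-d-\alpha}$. The sum of $G(u-b)$ over these points is at most $C|b|^\alpha$. Hence they contribute at most $C(r/|b|)^d$. \qed

The next lemma is the approximate factorization. In the main term, the part of the walk before the leap and the part after it appear as separate factors.

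\begin{lemma}\label{l:factor}
Let $0<z\le z_c$ and $f:\Z^d\to[0,\infty)$. Suppose that
$$
h(b):=\sum_{\gamma\in\sW}W_z(\gamma)f(b+e(\gamma))
$$
is finite for every $b$, and put $h[\xi]:=\sum_{\gamma\succeq\xi}W_z(\gamma)f(e(\gamma))$. Then
\begin{equation}\label{e:up}
h[\xi]\le W_z(\xi)\,h(e(\xi)),\qquad\xi\in\sW,
\end{equation}
and
\begin{equation}\label{e:low}
h[\xi]\ge W_z(\xi)\Big(h(b)-\eps_L\max_{|y|\le\rad\zeta}h(y)\Big),\qquad\xi=\zeta b\in\Gamma_L .
\end{equation}
\end{lemma}
\pf Cutting at the end of $\xi$ gives \eqref{e:up}. For \eqref{e:low}, let $r=\rad\zeta\ge1$. Every walk from $b$ that avoids $B_r$ is an admissible continuation of $\xi$. Cut each of the other walks from $b$ at its first visit to $B_r$. By Lemma \ref{l:return} and $W_z\le W$, these walks contribute at most $\eps_L\max_{B_r}h$ to $h(b)$. \qed

From now on, $L$ is large enough that $\eps_L\le1/2$.

\begin{prop}\label{p:leap}
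(a) $W(\Gamma_L)\le(1-\eps_L)^{-1}$.

\noindent(b) Infinity is inaccessible through $\sN_L$.

\noindent(c) $\Gamma_L$ is a section.
\end{prop}
\pf (a) Apply Lemma \ref{l:factor} with $z<z_c$ and $f=1$, so that $h$ is the constant $\chi(z)$. No element of $\Gamma_L$ is an initial segment of another. Hence
$$
\chi(z)\ge\sum_{\xi\in\Gamma_L}h[\xi]\ge(1-\eps_L)W_z(\Gamma_L)\chi(z).
$$
Divide by $\chi(z)$ and let $z\uparrow z_c$.

(b) By \eqref{e:Gamma}, \eqref{e:rate} and (a),
$$
\sum_{\zeta\in\sN_L,\ |\zeta|\ge L}W(\zeta)(\rad\zeta)^{-\alpha}\le CL^\alpha W(\Gamma_L)<\infty .
$$
The walks with fewer than $L$ steps have finite total weight.

(c) Consider a finite or infinite walk that leaves $B_\rho$, and let $\zeta b$ be its initial segment up to the first exit. Either $\zeta$ contains a leap or it does not. Accordingly, the walk has an initial segment in
\begin{equation}\label{e:dich}
\{\xi\in\Gamma_L:\xi\subset B_\rho\}\ \cup\ \sE(\sN_L,\rho).
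\end{equation}
So, under any dominated measure, the probability of never making a leap is at most $W(\sE(\sN_L,\rho))$ for every $\rho$. By (b) and Lemma \ref{l:exit}(b), this probability is zero. \qed

\section{The infinite self-avoiding walk}

\subsection{Limit in the length}

When $\alpha<d/2$, walks are sparse enough that a step longer than a large constant can take the place of a leap.

\begin{prop}\label{p:high}
Suppose that $\alpha<d/2$. Then
$$
\limsup_{s\to\infty}\,z_c\lambda(s)W(\sA_s)\le1 .
$$
In particular, $W(\sA_s)\le Cs^\alpha$ for all $s\ge1$.
\end{prop}
\pf Fix $\delta\in(0,1)$ and suppose that $z_c\lambda(s)W(\sA_s)>1+\delta$, the value $\infty$ being allowed. We show that this is impossible for large $s$.

By continuity and monotone convergence there is $z<z_c$ such that $X:=W_z(\sA_s)$ satisfies
$$
z\lambda(s)X=1+\delta .
$$
If $z\le1/2$, then $X\le2$ and the left side is at most $1$. Hence $z>1/2$ and $1\le X\le Cs^\alpha$.

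Let $k=\lceil(\log s)^2\rceil$. Take independent walks $\zeta^1,\dots,\zeta^k$ with law $W_z/X$ on $\sA_s$, and, independently, independent steps $x_1,\dots,x_{k-1}$ with law $D(x)\1_{\{|x|>s\}}/\lambda(s)$. Concatenate them in the order $\zeta^1,x_1,\zeta^2,\dots,x_{k-1},\zeta^k$. Cutting a walk at a marked vertex shows that $\sum_{\zeta\in\sA_s}(|\zeta|+1)W_z(\zeta)\le X^2$, so
\begin{equation}\label{e:length}
\E(|\zeta^i|+1)\le X\le Cs^\alpha .
\end{equation}

Fix $i<j$ and condition on everything except $x_i$. At most $(|\zeta^i|+1)(|\zeta^j|+1)$ values of $x_i$ make the translated copies of $\zeta^i$ and $\zeta^j$ meet, and each value has probability at most $Cs^{-d}$. By \eqref{e:length}, the concatenation fails to be self-avoiding with probability at most $Ck^2s^{2\alpha-d}$. Also,
$$
\P\Big(\sum_i|\zeta^i|>s^{2\alpha}\Big)+\P\Big(\max_i|x_i|>s^2\Big)\le Cks^{-\alpha}.
$$
Thus for large $s$, with probability at least $1/2$, the concatenation is a self-avoiding walk contained in $B_R$, where $R=s^{1+2\alpha}+ks^2$.

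A walk $\gamma$ obtained in this way determines its pieces, since the $x_i$ are its only steps longer than $s$. Its probability is therefore
$$
\frac{W_z(\gamma)}{X^k(z\lambda(s))^{k-1}}\le(1+\delta)^{1-k}W(\gamma).
$$
Summing over $\gamma\subset B_R$ and using Lemma \ref{l:box}, we get $(1+\delta)^{k-1}\le2S(R)\le CR^\alpha$. This fails for large $s$, because the left side grows faster than any power of $s$.

The last assertion follows from $\lambda(s)\asymp s^{-\alpha}$ and the monotonicity of $W(\sA_s)$ in $s$. \qed

\noindent\textbf{Proof of Theorem \ref{t:main}}:
(a) Existence is contained in Lemma \ref{l:exist}. For uniqueness we check the hypotheses of Lemma \ref{l:crit}.

If $\alpha<1$, they hold for the sets $\Gamma_L$ as $L\to\infty$. This follows from Proposition \ref{p:leap}, since $\eps_L\to0$ and every walk in $\Gamma_L$ has more than $L$ steps.

If $\alpha<d/2$, let $\Gamma'_s$ be the set of walks whose last step is their first step longer than $s$. Then $W(\Gamma'_s)\le z_c\lambda(s)W(\sA_s)$, so $\limsup_sW(\Gamma'_s)\le1$ by Proposition \ref{p:high}. Under a dominated measure, the probability that none of the first $n$ steps is longer than $s$ is at most $W(\{\zeta\in\sA_s:|\zeta|=n\})$. This tends to $0$ as $n\to\infty$ because $W(\sA_s)<\infty$. Hence $\Gamma'_s$ is a section. Finally,
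$$
W(\{\xi\in\Gamma'_s:|\xi|<k\})\le kz_c^k\lambda(s)\to0\qquad\text{as }s\to\infty .
$$

(b) This follows from (a) and Lemma \ref{l:exist}. \qed

\subsection{Martin kernel at infinity}

In this subsection $\alpha<1$. Let $|x_n|\to\infty$ and put
$$
g_n(y):=\frac{G(x_n-y)}{G(x_n)} .
$$
By Theorem \ref{t:martin}(a), $g_n(y)\le C$ for $|y|\le|x_n|/2$. It suffices to prove the remaining claims along a subsequence of each such sequence $(x_n)$. So we may assume that $g_n$ converges pointwise to a bounded function $g$, with $g(0)=1$.

\begin{lemma}\label{l:ui}
For every $u\in\Z^d$, $\ \sum_bD(b-u)\,|g_n(b)-g(b)|\to0$.
\end{lemma}
\pf The sum over $|b|\le|x_n|/2$ tends to $0$ by dominated convergence, as does the sum of $D(b-u)g(b)$ over the other $b$. If $n$ is large and $|b|>|x_n|/2$, then $D(b-u)\le C|b|^{-d-\alpha}$. Splitting according to whether $|b-x_n|\le|x_n|$, we get from Theorem \ref{t:martin}(a) that
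$$
\sum_{|b|>|x_n|/2}D(b-u)G(x_n-b)\le C|x_n|^{-d-\alpha}|x_n|^\alpha+C|x_n|^{-\alpha}|x_n|^{\alpha-d}.
$$
After division by $G(x_n)$, this is at most $C|x_n|^{-\alpha}$. \qed

Let $\pi_L(b):=W(\{\xi\in\Gamma_L:e(\xi)=b\})$. The function $g$ is almost harmonic for this kernel.

\begin{lemma}\label{l:harm}
For every $v\in\Z^d$,
$$
0\le\sum_b\pi_L(b)g(v+b)-g(v)\le2\eps_L\|g\|_\infty .
$$
\end{lemma}
\pf Apply Lemma \ref{l:factor} with $z=z_c$ and $f=\1_{\{x_n-v\}}$, so that $h(b)=G(x_n)g_n(v+b)$. Fix $\rho$. For large $n$, every walk from $0$ to $x_n-v$ has an initial segment in the set \eqref{e:dich}. By \eqref{e:up},
$$
g_n(v)\le\sum_{\xi\in\Gamma_L,\ \xi\subset B_\rho}W(\xi)g_n(v+e(\xi))+\sum_{\xi\in\sE(\sN_L,\rho)}W(\xi)g_n(v+e(\xi)).
$$
Only finitely many walks are contained in $B_\rho$. So we can let $n\to\infty$, using Lemma \ref{l:ui} for the last step in the second sum, to obtain
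$$
g(v)\le\sum_b\pi_L(b)g(v+b)+\|g\|_\infty W(\sE(\sN_L,\rho)).
$$
The first inequality now follows from Proposition \ref{p:leap}(b) and Lemma \ref{l:exit}(b).

Next, sum \eqref{e:low} over a finite set $F\subset\Gamma_L$, divide by $G(x_n)$ and let $n\to\infty$. This gives
$$
g(v)\ge\sum_{\xi\in F}W(\xi)\big(g(v+e(\xi))-\eps_L\|g\|_\infty\big).
$$
Let $F\uparrow\Gamma_L$ and use $W(\Gamma_L)\le2$. \qed

\noindent\textbf{Proof of Theorem \ref{t:martin}(b)}:
We show by oscillation reduction that $g$ is constant. For $\zeta\in\sN_L$ with $|\zeta|\ge L$, put $R_\zeta=L\rad\zeta\ge L$ and $Q_\zeta=\{b:R_\zeta<|b|\le2R_\zeta\}$. Summing over these $\zeta$, define
$$
\pi'(b):=\theta\sum_\zeta W(\zeta)R_\zeta^{-d-\alpha}\1_{Q_\zeta}(b).
$$
By \eqref{e:Gamma} and \eqref{e:rate}, there are constants $\theta>0$ and $\sigma\in(0,1)$, independent of $L$, such that $\pi'\le\pi_L$ and $\sum_b\pi'(b)\ge\sigma W(\Gamma_L)$. Hence
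\begin{equation}\label{e:rest}
\sum_b(\pi_L-\pi')(b)\le\frac{1-\sigma}{1-\eps_L}.
\end{equation}
Fix $y\in\Z^d$. The symmetric difference of $Q_\zeta$ and $Q_\zeta+y$ has at most $C|y|R_\zeta^{d-1}\le C|y|\,|Q_\zeta|/L$ points. Since $\sum_b\pi'(b)\le2$, it follows that
\begin{equation}\label{e:shift}
\sum_b|\pi'(b-y)-\pi'(b)|\le C|y|/L .
\end{equation}
Let $\Delta=\sup_v|g(v+y)-g(v)|<\infty$. Apply Lemma \ref{l:harm} at $v$ and at $v+y$, and write $\pi_L=(\pi_L-\pi')+\pi'$. By \eqref{e:rest} and \eqref{e:shift},
$$
\Delta\le\frac{1-\sigma}{1-\eps_L}\,\Delta+\Big(2\eps_L+\frac{C|y|}{L}\Big)\|g\|_\infty .
$$
Letting $L\to\infty$ gives $\Delta\le(1-\sigma)\Delta$. Thus $\Delta=0$ and $g(y)=g(0)=1$. \qed

\noindent\textbf{Proof of Theorem \ref{t:martin}(c)}:
Pass to a further subsequence along which $\P^{x_n}[\zeta]\to m(\zeta)$ for every $\zeta$. By \eqref{e:up}, $\P^{x_n}[\zeta]\le W(\zeta)g_n(e(\zeta))$, so $m\le W$ by part (b). If $x_n\ne e(\zeta)$, then $\P^{x_n}[\zeta]=\sum_{b\notin\zeta}\P^{x_n}[\zeta b]$. The terms are bounded by $z_cW(\zeta)D(b-e(\zeta))g_n(b)$, and these bounds converge in $\ell^1(\Z^d)$ by Lemma \ref{l:ui}. Hence $m$ satisfies \eqref{e:cons} and defines a dominated measure. By Theorem \ref{t:main}(a), this measure is $\nu$. \qed

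\section{Growth is purely exponential when $\alpha<d/2$}

In this section $\alpha<d/2$. We use the infinite walk to compare $c_{2n}$ with $c_n^2$.

\medskip
\noindent\textbf{Proof of Theorem \ref{t:growth}(a)}:
By Young's inequality and Proposition \ref{p:high},
$$
\|G_s*D_s*G_s\|_2\le W(\sA_s)^2\|D_s\|_2\le Cs^{2\alpha}s^{-\alpha-d/2}=Cs^{\alpha-d/2}.
$$
This is summable over dyadic $s$, so $\|G\|_2<\infty$ by \eqref{e:longest}. \qed

Put $a_n=c_n/\mu^n\ge1$ and $M_n=\max_{i\le n}a_i$. Note that $\log M_n=o(n)$. Let $p_n$ be the probability that two independent walks with law $\P_n$ meet only at $0$. Cutting a walk of length $2n$ at its midpoint and reversing the first half, we see that
\begin{equation}\label{e:double}
a_{2n}=p_na_n^2 .
\end{equation}

\begin{lemma}\label{l:pn}
(a) $\limsup_np_n\le p$, and $p_n\to p$ along every sequence $n\to\infty$ on which $M_n/a_n$ is bounded.

\noindent(b) $p\ge\mathsf B^{-2}$.
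\end{lemma}
\pf (a) Let $F_k$ be the event that the initial segments of length $k$ of two walks $\gamma,\gamma'$ meet only at $0$. By Theorem \ref{t:main} and Scheff\'e's lemma, $(\P_n\otimes\P_n)(F_k)\to(\nu\otimes\nu)(F_k)$ as $n\to\infty$. The limit decreases to $p$ as $k\to\infty$. This proves the first claim.

Let $G^{(i)}(y)$ be the $W$-weight of the $i$-step walks from $0$ to $y$. For $i\le n$,
$$
\P_n(\gamma_i=y)\le G^{(i)}(y)\,\frac{a_{n-i}}{a_n}\le G^{(i)}(y)\,\frac{M_n}{a_n}.
$$
If $F_k$ occurs but the walks meet outside $0$, then $\gamma_i=\gamma'_j$ for some $i,j$ with $i\vee j>k$. Hence
$$
(\P_n\otimes\P_n)(F_k)-p_n\le2\Big(\frac{M_n}{a_n}\Big)^2\sum_yG(y)\sum_{i>k}G^{(i)}(y).
$$
Since $\mathsf B<\infty$, the double sum tends to $0$ as $k\to\infty$. This proves the second claim.

(b) We recall the argument of \cite{BFF}, see also Section 1.5 of \cite{MS}. For $z<z_c$, the derivative $(z\chi(z))'=\sum_n(n+1)c_nz^n$ is the $W_z\otimes W_z$-weight of the pairs of walks that meet only at $0$. Given an arbitrary pair, cut both walks at the last vertex $y$ of the second walk that lies on the first. The two initial parts run from $0$ to $y$, and the two final parts meet only at $y$. Therefore
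$$
\chi(z)^2\le\mathsf B\,(z\chi(z))',\qquad\text{that is,}\qquad-\Big(\frac1{z\chi(z)}\Big)'\ge\frac1{\mathsf Bz^2}.
$$
Integrating from $z$ to $z_c$ gives
$$
\sum_na_n(z/z_c)^n=\chi(z)\le\frac{\mathsf B}{1-z/z_c},
$$
and so $\liminf_na_n\le\mathsf B$. By \eqref{e:double}, $p_n\ge a_n^{-2}$. Thus $p\ge\limsup_np_n\ge\mathsf B^{-2}$. \qed

\noindent\textbf{Proof of Theorem \ref{t:growth}(b)}:
We have $p>0$ by Lemma \ref{l:pn}(b). We claim that $(a_n)$ is bounded. Suppose not, and for each $n$ choose $n^*\le n$ with $a_{n^*}=M_n$. Then $n^*\to\infty$ and $M_{n^*}=a_{n^*}$. By Lemma \ref{l:pn}(a) and \eqref{e:double}, for all large $n$,
$$
M_{2n}\ge a_{2n^*}\ge\frac p2\,M_n^2 .
$$
Fix a large $n$ with $pM_n/2\ge2$. Iteration gives $pM_{2^jn}/2\ge2^{2^j}$ for all $j$. This contradicts $\log M_m=o(m)$ and proves the claim.

Since $a_n\ge1$, the sequence $M_n/a_n$ is now bounded, so $p_n\to p$. The sequence $b_n=\log(pa_n)$ is bounded, and by \eqref{e:double},
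$$
b_{2n}-2b_n=\log(p_n/p)\to0 .
$$
Hence $2\limsup_n|b_n|\le\limsup_n|b_n|<\infty$. So $b_n\to0$, which means that $a_n\to1/p$. \qed

\end{document}
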